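\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ch}{\operatorname{char}}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The Borel--Tits conjecture for isotropic groups]{On the Borel--Tits conjecture for abstract homomorphisms of isotropic algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
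Let $G$ be an absolutely almost simple, simply connected, isotropic group over an infinite field $k$. We prove the conjecture of Borel and Tits on abstract homomorphisms of $G(k)^+$ whenever $k$ has characteristic zero or finite degree of imperfection, with no restriction on the rank or type of $G$, on the target group, or on the target field. For the remaining fields $k$, we determine exactly when the conjecture holds: it fails in two explicit situations and is true in all others.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{S:I}

The purpose of this paper is to settle the conjecture of Borel and Tits (\cite{BT}, 8.19) for all simply connected isotropic simple groups. In \cite{IR1}, I.~Rapinchuk proved it for $\mathbf{SL}_{n,D}$, where $n\geq 3$ and $D$ is a central division algebra in characteristic zero, assuming that the target field is algebraically closed. We treat groups of every type and every positive relative rank, in every characteristic, and over every target field.

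We start with the formulation of the problem. Let $G$ be an algebraic group over an infinite field $k$. The unipotent radicals of its parabolic $k$-subgroups have $k$-points that generate a normal subgroup $G^+=G(k)^+$ of $G(k)$. Given another field $k'$, a finite-dimensional commutative $k'$-algebra $C$, and a ring homomorphism $f\colon k\to C$, we form the Weil restriction
$$
G^f=R_{C/k'}(G\times_{k,f}C)
$$
and write $F\colon G(k)\to G(C)=G^f(k')$ for the map induced by $f$. If $G'$ is an algebraic $k'$-group, a {\it standard description} of an abstract homomorphism $\rho\colon G^+\to G'(k')$ consists of such a pair $(C,f)$ and a homomorphism of algebraic $k'$-groups $\sigma\colon G^f\to G'$ with
$$
\rho=\sigma\circ F\vert_{G^+}.
$$
In the form given in \cite{IR3}, the conjecture reads as follows.

\vskip2mm
\noindent (BT) \ \ \parbox{13.5cm}{\it If $\rho\colon G(k)\to G'(k')$ is an abstract homomorphism and $\rho(G^+)$ is Zariski-dense in $G'$, then $\rho\vert_{G^+}$ has a standard description.}
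\vskip2mm

We say that a field $E$ has {\it finite degree of imperfection} if either $\ch E=0$, or $\ch E=p>0$ and $[E:E^p]<\infty$. Perfect fields, their finitely generated extensions, and local fields all have this property. The {\it type} of a group always means its absolute type, and ``type $C$'' means $C_n$ with $n\geq1$, so it includes $A_1$ and $B_2$.

\begin{mainthm}\label{T:1}
Let $G$ be an absolutely almost simple, simply connected, isotropic group over an infinite field $k$, and let $k'$ be a field. Assume that at least one of the following holds:
\begin{itemize}
\item[(i)] $k$ has finite degree of imperfection (for instance, $\ch k=0$);
\item[(ii)] $k'$ has finite degree of imperfection, and $G$ is not of type $C$ if $\ch k=2$.
\end{itemize}
Then for any algebraic $k'$-group $G'$, every abstract homomorphism $\rho\colon G^+\to G'(k')$ has a standard description in which $f(k)$ is Zariski-dense in $C$.
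\end{mainthm}

Our second result shows that the hypotheses cannot be weakened for any $G$, $k$, and $k'$, except in the case where there are no homomorphisms to describe.

\begin{mainthm}\label{T:2}
Let $G$, $k$, $k'$ be as in Theorem \ref{T:1}, but assume that both {\rm (i)} and {\rm (ii)} fail. If $k$ embeds in a finite extension of $k'$, then {\rm (BT)} is false for some algebraic $k'$-group $G'$ and some $\rho\colon G(k)\to G'(k')$. Otherwise, every homomorphism from $G^+$ to the $k'$-points of an algebraic group is trivial.
\end{mainthm}

For example, $SL_2(k)$ with $k=\mathbb F_2(t_1,t_2,\dots)$ has a three-dimensional representation over $\bar k$ with no standard description. In characteristic zero, Theorem \ref{T:1} extends to groups that are not reductive.

\begin{mainthm}\label{T:3}
Let $G$ be a connected perfect algebraic group over a field $k$ of characteristic zero. Suppose that $G/R_u(G)$ is simply connected and has no $k$-anisotropic factors. Then for any field $k'$ and any algebraic $k'$-group $G'$, every homomorphism $G^+\to G'(k')$ has a standard description.
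\end{mainthm}

Let us compare these statements with earlier work. Borel and Tits \cite{BT} dealt with reductive $G'$, and Tits \cite{T2} sketched the case $k=k'=\mathbb R$. For split groups in characteristic zero, Lifschitz and A.~Rapinchuk \cite{LR} treated targets with commutative unipotent radical. I.~Rapinchuk \cite{IR} removed that assumption in rank $\geq2$, for $k'$ algebraically closed, and then obtained the result on $\mathbf{SL}_{n,D}$ quoted above. More recently, I.~Rapinchuk and Ruiter \cite{RR} handled the quasi-split groups $\mathrm{SU}_{2n}$, $n\geq 2$, in characteristic zero, again for targets with commutative unipotent radical. In positive characteristic there are the results of Seitz \cite{Se} over perfect fields and those of Boyarchenko and I.~Rapinchuk \cite{BR} on Chevalley groups.

It is reported in \cite{IR3} and (\cite{RR}, Remark 1.1), without details, that Conrad and Prasad derived counterexamples to (BT) over fields with $[k:k^2]=2$ from the pseudo-reductive groups of (\cite{CGP}, Ch.~9). By Theorem \ref{T:1}, with the definition above there is no such counterexample whose source is a simply connected isotropic simple group. It matters here that $f$ is an arbitrary ring homomorphism and that $C$ may be inseparable over $k'$. For instance, if $k=k^2\oplus tk^2$, then the map $x=a^2+tb^2\mapsto b$ is not polynomial in $x$, but it is a $k$-linear function of $f(x)=\sqrt x\in k^{1/2}$.

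The proof of Theorem \ref{T:1} has two parts. First we construct $C$ by letting a torus act on the additive functions on the closure of the image of a root subgroup. Attaching a ring to such a closure is an idea found in \cite{BT}, \cite{KS}, and \cite{IR}. In the last two papers the multiplication comes from commutator relations, which require rank $\geq2$; our construction does not use them. Then we show that the Zariski closure of the graph of $\rho$ is a central extension of $G^f$ and that this extension is trivial. As in \cite{IR} and \cite{IR1}, we use Stein's theorem \cite{St} on generators of $K_2$, and a maximal torus plays the part that a maximal subfield of $D$ plays in \cite{IR1}. Gille's description of $G^+$ by $R$-equivalence \cite{Gi} supplies enough points of this torus inside $G^+$. No presentation of $G^+$ is needed.

In \S\ref{S:P}, we collect the facts about the functor $X\mapsto X^f$ that we need. Root subgroups are analyzed in \S\ref{S:R}, and Theorem \ref{T:1} is proved in \S\ref{S:M}. The counterexamples are constructed in \S\ref{S:C}. In \S\ref{S:A}, we describe homomorphisms defined on all of $G(k)$, pass to semisimple groups, and prove Theorem \ref{T:3}.

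\vskip2mm
\noindent{\bf Notations and conventions.} Algebraic groups are smooth and affine. Rings and their homomorphisms are unital, and the algebra $C=0$ is allowed. The field $k$ is always infinite, $k_s$ is a separable closure of $k$, and $K$ is an algebraic closure of $k'$. Topological terms refer to the Zariski topology. We fix a closed embedding $G'\subset SL_m$, so that $G'$ is closed in the space $M_m$ of matrices. Recall that the closure of a subgroup of $G'(k')$ is a smooth $k'$-subgroup whose formation commutes with field extensions.

\section{Preliminaries on restriction of scalars}\label{S:P}

In this section, we introduce the class of maps to which $\rho$ will be shown to belong. Let $f\colon k\to C$ be as in \S\ref{S:I}. For an affine $k$-scheme $X$ of finite type, let $X^f$ be the affine $k'$-scheme with $X^f(R)=X(C\otimes_{k'}R)$, and let $F\colon X(k)\to X^f(k')$ be the natural map. The functor $X\mapsto X^f$ preserves products, open and closed immersions, and smooth morphisms. If $X$ is smooth and geometrically connected, so is $X^f$, and for an algebraic group $J$ we have $\Lie J^f=\Lie J\otimes_kC$ (see \cite{CGP}, A.5 and A.7). If $C\neq0$, $X_0\subset X$ is open, and $x\in X(k)$, then $F(x)\in X_0^f$ if and only if $x\in X_0$.

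We call $f$ {\it dense} if $f(k)$ is dense in $C$, regarded as an affine space over $k'$. A map $\varphi\colon X(k)\to M_m(k')$ is {\it $f$-regular} if $\varphi=t\circ F$ for a $k'$-morphism $t\colon X^f\to M_m$. It is {\it quasi-regular} if it is $f$-regular for some $(C,f)$. Taking products of algebras, we see that finitely many quasi-regular maps are $f$-regular for a common $f$. So quasi-regularity is preserved by pointwise products, as well as by precomposition with $k$-morphisms.

\begin{lemma}\label{L:Rat}
If $f$ is dense and $X$ is a smooth affine $k$-rational variety, then $F(X(k))$ is dense in $X^f$.
\end{lemma}
\begin{proof}
We may assume $C\neq0$. Let $X_0\subset X$ be a nonempty affine open set isomorphic to an open subset of $\A^d$. Then $X_0^f$ is open in $(\A^d)^f$, where $f(k)^d$ is dense. So $F(X_0(k))$ is dense in $X_0^f$, which is a nonempty open subset of the irreducible variety $X^f$.
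\end{proof}

The next lemma allows us to restrict attention to dense homomorphisms.

\begin{lemma}\label{L:Dense}
Suppose that $k$ or $k'$ has finite degree of imperfection. For any $f\colon k\to C$, there exist a dense $f'\colon k\to C'$ and $k'$-morphisms $X^{f'}\to X^f$, natural in $X$ and compatible with the maps from $X(k)$. In particular, every $f$-regular map is $f'$-regular.
\end{lemma}
\begin{proof}
We may assume $C\neq0$, so that $\ch k=\ch k'$. We will choose $C'$ to be spanned by $f'(k)$. The closure $Z$ of $f'(k)$ in $C'\otimes_{k'}K$ is a subring, so density will follow once we know that $Z\supset K\cdot1$. In characteristic zero this is automatic, since $Z\supset\Q$, and we take for $C'$ the span of $f(k)$ in $C$.

Now let the characteristic be $p>0$, and write $C=\prod C_j$ with $C_j$ local. Composing $f$ with the $k'$-algebra homomorphisms $C_j\to K$ gives a finite set $\Sigma_j$ of embeddings $k\to K$, which is a single orbit of $\mathrm{Aut}(K/k')$. The group $p^{\Z}$ acts on the set of finite orbits by $\Sigma\mapsto\Sigma^q=\{\varphi^q\mid\varphi\in\Sigma\}$, where $\varphi^q(x)=\varphi(x)^q$. The action is free because $k$ is infinite. Choose integers $q_j\in p^{\Z}$ so that any two of the sets $\Sigma_j^{1/q_j}$ are either equal or in different $p^{\Z}$-orbits. Let $C^\flat$ be the ring $C$ with the new $k'$-algebra structure
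$$
\lambda*(c_j)_j=(\lambda^{q_j}c_j)_j,
$$
let $C'$ be the span of $f(k)$ in $C^\flat$, and let $f'\colon k\to C'$ be given by $f$.

If $[k':k'^p]<\infty$, then $C^\flat$ is finite-dimensional. Suppose instead that $[k:k^p]<\infty$, and put $q=\max q_j$. If $\{e_i\}$ is a union of bases of the $C_j$, then every $q$th power in $C^\flat$ lies in the $*$-span of the $e_i^q$. So $f(k^q)$ spans a finite-dimensional space, and hence so does $f(k)$. Thus $C'$ is finite-dimensional in both cases. For a commutative $k'$-algebra $R$, the formula $c\otimes r\mapsto(c_j\otimes r^{q_j})_j$ defines a homomorphism of $k$-algebras $C'\otimes_{k'}R\to C\otimes_{k'}R$. These homomorphisms give the morphisms $X^{f'}\to X^f$.

It remains to prove density. Write $C'\otimes_{k'}K=B_1\times\dots\times B_r$ with $B_i$ local, and let $\varphi_i\colon k\to K$ be given by the residue map of $B_i$. The $\varphi_i$ are distinct because $f'(k)$ spans $C'$. They belong to $\bigcup\Sigma_j^{1/q_j}$ because $C^\flat$ is integral over $C'$. By the choice of the $q_j$, the embeddings $\varphi_i^{p^e}$, for $1\leq i\leq r$ and $e\geq0$, are therefore pairwise distinct. For a sufficiently large power $q$ of $p$,
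$$
f'(x^q)=(\varphi_1(x)^q,\dots,\varphi_r(x)^q)\in K^r\subset B_1\times\dots\times B_r .
$$
A proper closed subgroup of $K^r$ is annihilated by a nonzero additive polynomial. By linear independence of characters, the elements just displayed are thus dense in $K^r$. Hence $Z\supset K\cdot 1$.
\end{proof}

\begin{lemma}\label{L:Ext}
Let $J$ be a connected algebraic $k$-group which is $k$-rational as a variety, let $f$ be dense, and let $\rho\colon J(k)\to G'(k')$ be a homomorphism. If $\rho$ is $f$-regular on $J_0(k)$ for some nonempty affine open $J_0\subset J$, then $\rho=\sigma\circ F$ for a $k'$-homomorphism $\sigma\colon J^f\to G'$.
\end{lemma}
\begin{proof}
Write $\rho=t\circ F$ on $J_0(k)$. By Lemma \ref{L:Rat}, $t$ maps $J_0^f$ into $G'$. The same lemma, applied to $Y=\{(x,y)\in J_0\times J_0\mid xy\in J_0\}$, shows that $t(xy)=t(x)t(y)$ on $Y^f$. The formula $t(x)=t(xy)t(y)^{-1}$, with $y$ a suitable $K$-point, now shows that the rational map $t$ is defined at every point of $J^f$. So it extends to a homomorphism $\sigma$. Finally, $\sigma\circ F=\rho$ because $J(k)=J_0(k)J_0(k)$.
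\end{proof}

\section{Abstract homomorphisms of root subgroups}\label{S:R}

In \S\S\ref{S:R}--\ref{S:C}, the group $G$ is absolutely almost simple, simply connected, and $k$-isotropic, with Lie algebra $\g$. Our aim in this section is to describe $\rho$ on two opposite unipotent subgroups (Proposition \ref{P:U}).

Let $S$ be a maximal split torus, $T\supset S$ a maximal $k$-torus, and $\Phi$ the absolute root system with respect to $T$. Put $T^+=T(k)\cap G^+$ and $M=Z_G(S)$. Let $U=U^+$ and $U^-$ be the unipotent radicals of opposite minimal parabolic $k$-subgroups containing $M$. We use the following standard facts.

\vskip1mm
\noindent (S1) For every field $E\supset k$, the group $G(E)^+$ is generated by $U^{+}(E)$ and $U^-(E)$ (\cite{BT}, 6.2). The group $G^+$ is dense in $G$ and perfect, and its proper normal subgroups are central \cite{T1}.

\vskip1mm
\noindent (S2) As a variety, $U^\pm$ is an affine space. It is the product of the relative root groups $U_a$, for $a$ running through the nondivisible positive (resp.\ negative) relative roots. If $2a$ is not a root, then over $k_s$ the group $U_a$ is the direct product of the absolute root groups $U_\alpha$ with $\alpha\vert_S=a$. If $2a$ is a root, then $U_a/U_{2a}$ is a vector group on which $S$ acts linearly through $a$, and $U_a(k)$ maps onto its $k$-points (\cite{BT1}, \S3).

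\vskip1mm
\noindent (S3) Let $b$ be a relative root such that $2b$ is not a root. Then there is a $k$-homomorphism $SL_2\to G$ that embeds the two standard unipotent subgroups in $U_b$ and $U_{-b}$ and restricts on the diagonal torus to a cocharacter $b^\vee$ of $S$ with $\langle b,b^\vee\rangle=2$ (\cite{BT1}, 7.2).

\vskip1mm
\noindent (S4) If $G$ is not of type $C$, then for each $\alpha\in\Phi$ there is $\beta\in\Phi$ with $\langle\alpha,\beta^\vee\rangle=1$. Indeed, $\alpha$ is conjugate to a simple root that has a neighbor of at least the same length in the Dynkin diagram.

\vskip1mm
We also need Gille's theorem (\cite{Gi}, Th\'eor\`eme 7.2), which holds in all characteristics: {\it for every field $E\supset k$, the group $G(E)^+$ consists of the elements of $G(E)$ that are $R$-equivalent to the identity.}

\begin{lemma}\label{L:R}
Let $j\colon J\to G$ be a $k$-homomorphism, where $J$ is connected and $k$-rational. Then $j(J(E))\subset G(E)^+$ for every field $E\supset k$.
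\end{lemma}
\begin{proof}
Since $J(E)$ is dense, any two of its points can be translated simultaneously into an open set that is isomorphic to an open subset of an affine space. There they are joined by a line. So all points of $J(E)$ are $R$-equivalent, and Gille's theorem applies.
\end{proof}

\begin{lemma}\label{L:T}
Let $f\colon k\to C$ be dense, with $k'$ arbitrary.
\begin{itemize}
\item[(a)] $F(T^+)$ is dense in $T^f$.
\item[(b)] The spaces $\Ad(F(g))\Lie U^f$, $g\in G^+$, span $\Lie G^f$, and $F(G^+)$ is dense in $G^f$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $E/k$ be a finite separable extension splitting $T$. The torus $J=R_{E/k}(T_E)$ is $k$-rational and the norm map $J\to T$ is smooth. By Lemma \ref{L:R}, it sends $J(k)$ into $T^+$. The map $J^f\to T^f$ is smooth, hence dominant, and $F(J(k))$ is dense in $J^f$ by Lemma \ref{L:Rat}.

(b) The span of the $G^+$-conjugates of $\Lie U$ is a $G$-submodule, hence an ideal, of $\g$. The highest root and the highest short root occur in $\Lie U$. So over $k_s$ this ideal contains all root spaces. It then contains the coroot vectors, which span $\Lie T$ because $G$ is simply connected. Thus it equals $\g$, and tensoring with $C$ gives the first claim. The closure of $F(G^+)$ is a smooth subgroup containing the $F(G^+)$-conjugates of $U^f$. It therefore has the same Lie algebra as the connected group $G^f$, and so equals $G^f$.
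\end{proof}

The algebra $C$ will come from the following lemma.

\begin{lemma}\label{L:Add}
Let $L/k$ be a finite extension and $\nu\colon L\to G'(k')$ a homomorphism of the additive group of $L$. Let $\Theta\subset L^\times$ be a subset such that for each $\theta\in\Theta$, there is $g_\theta\in G'(k')$ with
$$
g_\theta\,\nu(x)\,g_\theta^{-1}=\nu(\theta x)\quad\text{for all }x\in L.
$$
Suppose that the subring $L_0$ generated by $\Theta$ is an infinite field.
\begin{itemize}
\item[(a)] If $\nu$ is nontrivial, then $L_0$ embeds in a finite extension of $k'$.
\item[(b)] If $[L:L_0]<\infty$, then $\nu$ is quasi-regular, where $L$ is regarded as the set of $k$-points of an affine space.
\end{itemize}
\end{lemma}
\begin{proof}
Let $W$ be the closure of $\nu(L)$, a commutative algebraic $k'$-group. Consider the elements $l\in L$ for which there is a $k'$-endomorphism $e(l)$ of $W$ with $e(l)\nu(x)=\nu(lx)$ for all $x$. They form a subring containing $\Theta$, and $e(l)$ is unique by density. So we get a ring homomorphism $e\colon L_0\to\mathrm{End}(W)$.

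The component group of $W_K$ and the character group of its maximal torus are thus vector spaces over the infinite field $L_0$. They are finitely generated abelian groups, so both vanish, and $W$ is connected and unipotent. If $\ch k'=p>0$, then $e(p)$ is nilpotent, and hence zero because $L_0$ is a field. In every characteristic, it follows that $W_K$ is a vector group (\cite{Ser}, Ch.~VII). So $K[W]$ is generated by additive functions. Additivity is a linear condition defined over $k'$, and therefore $k'[W]$ is generated by additive functions as well.

Let $\mathcal A$ be the space of additive functions on $W$ that are restrictions of polynomials of degree $\leq d$ on $M_m$, where $d$ is so large that $\mathcal A$ generates $k'[W]$. This space is finite-dimensional and stable under conjugation by the $g_\theta$. The rule $h\mapsto h\circ e(l)$ defines a $k'$-linear action of the {\it ring} $L_0$ on the additive functions. Since $\mathcal A$ is stable under $\Theta$, it is stable under $L_0$.

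Let $V$ be the dual of $\mathcal A$, and let $C_0\subset\mathrm{End}_{k'}(V)$ be the commutative $k'$-algebra generated by the image of $L_0$. Evaluation identifies $W$ with a closed subgroup of $V$, and then $\nu\colon L\to V$ is $L_0$-linear. If $\nu$ is nontrivial, then $C_0\neq0$, and passing to a residue field of $C_0$ proves (a).

For (b), put $C=L\otimes_{L_0}C_0$. This is a finite-dimensional $k'$-algebra, and $f(x)=x\otimes1$ defines a ring homomorphism $k\to C$. The map $\nu$ extends to a $C_0$-linear map $\tilde\nu\colon C\to V$. If $b_1,\dots,b_r$ is a basis of $L/k$ and $x_i\in k$, then
$$
\nu\Big(\sum x_ib_i\Big)=\tilde\nu\Big(\sum f(x_i)(b_i\otimes1)\Big),
$$
which is a $k'$-linear function of $(f(x_1),\dots,f(x_r))$. Since the inclusion $W\to M_m$ extends to a polynomial map on $V$, we conclude that $\nu$ is $f$-regular.
\end{proof}

\begin{prop}\label{P:U}
Under the hypotheses of Theorem \ref{T:1}, there exist a dense $f\colon k\to C$ and $k'$-homomorphisms $\sigma^\pm\colon(U^\pm)^f\to G'$ such that $\rho=\sigma^\pm\circ F$ on $U^\pm(k)$.
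\end{prop}
\begin{proof}
First let $b$ be a relative root such that $2b$ is not a root. We claim that $\rho$ is quasi-regular on $U_b(k)$. By (S2) and Galois descent, $U_b$ is a product of groups $R_{L/k}(\Ga)$, one for each Galois orbit of roots $\alpha$ restricting to $b$. Here $L\subset k_s$ is the field of definition of $\alpha$, and $t\in T(k)$ acts on the $k$-points of this factor as multiplication by $\alpha(t)\in L$. We apply Lemma \ref{L:Add}(b) with $\Theta=\alpha(T^+)$.

By (S3), $\Theta$ contains all squares of $k^\times$. So $L_0\supset k$ if $\ch k\neq2$, and $L_0\supset k^2$ if $\ch k=2$. In either case $L$ is algebraic over this subfield, so $L_0$ is an infinite field. Moreover $[L:L_0]<\infty$, except possibly when $\ch k=2$ and $[k:k^2]=\infty$.

In this remaining case, $G$ is not of type $C$ by hypothesis. Since $[L^2:k^2]<\infty$, the field $L_0L^2$ is finite over $L_0$, and it suffices to show that $L_0L^2=L$. If not, there is a nonzero derivation $\partial\colon L\to L$ vanishing on $L_0$. It extends to $k_s$, and it is nonzero on $k$ because $L/k$ is separable. Consider the ring homomorphism
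$$
k_s\to k_s[\varepsilon],\qquad x\mapsto x+\partial(x)\varepsilon\qquad(\varepsilon^2=0),
$$
and its restriction $f_1$ to $k$, taking $k_s$ as the target field. The closure of $f_1(k)$ is a subring containing $k^2$, hence all scalars, and it also contains a nonscalar element. So $f_1$ is dense. The character $\alpha$ induces a homomorphism $T^{f_1}\to R_{k_s[\varepsilon]/k_s}(\Gm)$. It is surjective, because the cocharacter $\beta^\vee$ from (S4) provides a section. But $\partial$ vanishes on $\alpha(T^+)$, so the image of $T^+$ lands in the proper closed subgroup $\Gm$. This contradicts Lemma \ref{L:T}(a) and proves the claim.

Next suppose that $a$ and $b=2a$ are both relative roots, and put $\lambda=b^\vee$, so that $\langle a,\lambda\rangle=1$. Let $y_\pm\colon\Ga\to U_{\pm b}$ be the maps given by (S3). Then
$$
\lambda(s)=w(s)w(1)^{-1},\quad\text{where}\quad w(s)=y_+(s)\,y_-(-s^{-1})\,y_+(s).
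$$
By the claim, $\rho\circ\lambda$ is quasi-regular on $\Gm(k)$. Choose $u_1,\dots,u_d\in U_a(k)$ lifting a basis of $U_a/U_{2a}$. The morphism
$$
\Gm^d\times U_{2a}\to U_a,\qquad(s_1,\dots,s_d,v)\mapsto\Big(\prod_{i=1}^d\lambda(s_i)\,u_i\,\lambda(s_i^{-1})\Big)v
$$
is an isomorphism onto the preimage of the open subset of $U_a/U_{2a}$ on which all coordinates are nonzero. Its composition with $\rho$ is a product of quasi-regular maps.

It now follows from (S2) that $\rho$ is quasi-regular on the $k$-points of nonempty affine open subsets of $U^+$ and of $U^-$. Lemmas \ref{L:Dense} and \ref{L:Ext} complete the proof.
\end{proof}

\section{Abstract homomorphisms of isotropic groups}\label{S:M}

We now prove Theorem \ref{T:1}. Fix $f$ and $\sigma^\pm$ as in Proposition \ref{P:U}. If $C=0$, then $\rho$ is trivial by (S1), so we assume $C\neq0$. Groups of type $C$ can be handled directly.

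\begin{prop}\label{P:C}
Theorem \ref{T:1} holds if $G$ is of type $C$.
\end{prop}
\begin{proof}
In every characteristic, $G=\{g\in A^\times\mid g^*g=1\}$ for a central simple algebra $A$ with a symplectic involution $*$ (\cite{KMRT}, \S26). The Cayley transform $g\mapsto(1+g)^{-1}$, with inverse $x\mapsto x^{-1}-1$, is a birational map from $G$ to the affine space $\{x\in A\mid x+x^*=1\}$. So $G$ is $k$-rational, and Lemma \ref{L:R} gives $G(E)=G(E)^+$ for all $E\supset k$. In particular, $\rho$ is defined on $G(k)$.

Apply this equality and (S1) to the generic point of $G$, with $E=k(G)$. We obtain a nonempty affine open $G_0\subset G$ and $k$-morphisms $u_1,\dots,u_r$, each from $G_0$ to $U^+$ or $U^-$, such that $g=u_1(g)\cdots u_r(g)$ on $G_0$. Hence $\rho$ is $f$-regular on $G_0(k)$, and Lemma \ref{L:Ext} applies.
\end{proof}

For the rest of the section, $G$ is not of type $C$. For a subset $Y\subset G^+$, put
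$$
\Gamma(Y)=\{(F(g),\rho(g))\mid g\in Y\}.
$$
Let $H\subset G^f\times G'$ be the closure of $\Gamma(G^+)$, let $\pi\colon H\to G^f$ be the projection, and let $N$ be the kernel of $\pi$ on $H(K)$. We will show that $\pi$ is an isomorphism. By Lemma \ref{L:Rat}, the closure $\tilde U^\pm$ of $\Gamma(U^\pm(k))$ is the graph of $\sigma^\pm$. So $\pi$ maps $\tilde U^\pm$ isomorphically onto $(U^\pm)^f$.

\begin{lemma}\label{L:H}
The group $H(K)$ is perfect and is generated by $\tilde U^+(K)$ and $\tilde U^-(K)$. The morphism $\pi$ is smooth and surjective.
\end{lemma}
\begin{proof}
The subgroup generated by the connected groups $\tilde U^\pm(K)$ is closed and connected (\cite{Bo}, 2.2) and contains $\Gamma(G^+)$, so it equals $H(K)$. The commutator subgroup of $H(K)$ is closed, and it contains $\Gamma(G^+)$ because $G^+$ is perfect. Finally, the image of $d\pi$ contains $\Ad(F(g))\Lie U^f$ for all $g\in G^+$, so $d\pi$ is surjective by Lemma \ref{L:T}(b). As $G^f$ is connected, the last assertion follows.
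\end{proof}

\begin{lemma}\label{L:Cen}
The subgroup $N$ is central in $H(K)$, and $\tilde T:=\pi^{-1}(T^f)(K)$ is commutative.
\end{lemma}
\begin{proof}
Let $\Omega=U^-MU^+$ be the big cell of $G$. Multiplication is an isomorphism from $\tilde U^-\times\pi^{-1}(M^f)\times\tilde U^+$ onto the open subset $\pi^{-1}(\Omega^f)$ of $H$. If $g\in G^+$ and $F(g)\in\Omega^f$, then $g\in\Omega(k)$. So $g=u^-zu^+$ with $u^\pm\in U^\pm(k)$, and necessarily $z\in M(k)\cap G^+$. Since $\Gamma(G^+)$ meets $\pi^{-1}(\Omega^f)$ in a dense subset, projection to the middle factor shows that $\Gamma(M(k)\cap G^+)$ is dense in $\pi^{-1}(M^f)$.

This dense subgroup normalizes $\Gamma(U^\pm(k))$, and hence $\tilde U^\pm$. Therefore $\pi^{-1}(M^f)(K)$, which contains $N$, normalizes $\tilde U^\pm(K)$. Since $N$ is normal, we get
$$
[N,\tilde U^\pm(K)]\subset N\cap\tilde U^\pm(K)=\{1\}.
$$
By Lemma \ref{L:H}, $N$ is central.

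The closure $T_1$ of $\Gamma(T^+)$ is commutative. Its image under $\pi$ is closed, so it equals $T^f$ by Lemma \ref{L:T}(a). Thus $\tilde T=T_1(K)N$ is commutative.
\end{proof}

Put $B=C\otimes_{k'}K$. This is a product of local artinian rings with residue field $K$, so $k\to B$ extends to a homomorphism $k_s\to B$. Hence $G_B$ is split, with split maximal torus $T_B$. We identify $G^f(K)=G(B)$ with the simply connected Chevalley group of type $\Phi$ over $B$, with root elements $e_\alpha(b)$. Since $B$ is a $K$-algebra, this group contains the Chevalley group over $K$, whose maximal torus we denote by $T_0\subset (T^f)_K$.

Note that $\Phi$ has rank $\geq2$. The Steinberg group $\St(\Phi,B)$ is generated by symbols $x_\alpha(b)$, subject to additivity in $b$ and the Chevalley commutator relations for pairs of nonopposite roots. For $u\in B^\times$, one sets
$$
w_\alpha(u)=x_\alpha(u)x_{-\alpha}(-u^{-1})x_\alpha(u),\qquad h_\alpha(u)=w_\alpha(u)w_\alpha(1)^{-1}.
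$$
The ring $B$ is semilocal and is generated by its units. Therefore {\it the natural map $\St(\Phi,B)\to G(B)$ is surjective, and its kernel $K_2(\Phi,B)$ is generated by the symbols $h_\alpha(uv)h_\alpha(u)^{-1}h_\alpha(v)^{-1}$.} The first assertion is classical, and the second is Stein's theorem (\cite{St}, Theorem 2.13).

\begin{lemma}\label{L:Lift}
There is a surjective homomorphism $\tau\colon\St(\Phi,B)\to H(K)$ with $\pi(\tau(x_\alpha(b)))=e_\alpha(b)$.
\end{lemma}
\begin{proof}
We work with $K$-points. Choose a torus $\tilde T_0\subset H_K$ that maps onto $T_0$. For a cocharacter $\lambda$ of $\tilde T_0$, consider the subgroup
$$
U_H(\lambda)=\{h\in H(K)\mid\lim_{s\to0}\lambda(s)h\lambda(s)^{-1}=1\},
$$
and define $U_{G^f}(\pi\lambda)$ in the same way. The map $U_H(\lambda)\to U_{G^f}(\pi\lambda)$ is surjective because $\pi$ is flat and surjective (\cite{CGP}, Corollary 2.1.9). It is injective because $N$ is central. Let $s_\lambda$ be the inverse homomorphism. Since $\tilde T$ centralizes $\lambda$, the map $s_\lambda$ commutes with conjugation by $\tilde T$.

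Given $\alpha\in\Phi$, fix $t\in\tilde T_0$ with $c=\alpha(\pi(t))\neq1$. If $\langle\alpha,\pi\lambda\rangle>0$, then $e_\alpha(B)\subset U_{G^f}(\pi\lambda)$ and
$$
s_\lambda\big(e_\alpha((c-1)b)\big)=[t,s_\lambda(e_\alpha(b))].
$$
The right side is unchanged if $s_\lambda(e_\alpha(b))$ is replaced by any other lift of $e_\alpha(b)$. As $c-1\in K^\times$, it follows that $\tilde e_\alpha(b):=s_\lambda(e_\alpha(b))$ does not depend on $\lambda$.

The roots occurring in any one defining relation of $\St(\Phi,B)$ are all positive on a suitable $\pi\lambda$. Applying $s_\lambda$, we see that the elements $\tilde e_\alpha(b)$ satisfy this relation. So $\tau(x_\alpha(b))=\tilde e_\alpha(b)$ defines a homomorphism. We have $H(K)=\mathrm{im}(\tau)N$ with $N$ central, and $H(K)$ is perfect. Hence $\tau$ is surjective.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:1}.} By Lemma \ref{L:Lift}, $N=\tau(K_2(\Phi,B))$. Let $\alpha\in\Phi$ and choose $\beta$ as in (S4). In $\St(\Phi,B)$, conjugation by $h_\beta(v)$ sends $x_{\pm\alpha}(b)$ to $x_{\pm\alpha}(v^{\pm1}b)$, so
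$$
h_\beta(v)h_\alpha(u)h_\beta(v)^{-1}=w_\alpha(uv)w_\alpha(v)^{-1}=h_\alpha(uv)h_\alpha(v)^{-1}.
$$
The elements $\tau(h_\beta(v))$ and $\tau(h_\alpha(u))$ lie in the commutative group $\tilde T$. Hence
$$
\tau(h_\alpha(uv))=\tau(h_\alpha(u))\,\tau(h_\alpha(v)).
$$
Thus $\tau$ kills all symbols, and $N=\{1\}$. The scheme-theoretic kernel of $\pi$ is smooth by Lemma \ref{L:H}, so it is trivial, and $\pi$ is a $k'$-isomorphism. Composing $\pi^{-1}$ with the projection $H\to G'$, we obtain $\sigma\colon G^f\to G'$ with $\sigma\circ F=\rho$ on $G^+$. Together with Proposition \ref{P:C}, this proves the theorem. \hfill$\Box$

\section{Counterexamples over fields of infinite degree of imperfection}\label{S:C}

This section contains the proof of Theorem \ref{T:2}. We assume throughout that $\ch k=p>0$ and $[k:k^p]=\infty$. The first construction modifies the classical cocycle that measures the failure of a symplectic transformation in characteristic $2$ to preserve a quadratic form.

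\begin{prop}\label{P:Ex1}
Suppose that $p=2$ and $G$ is of type $C_n$. Let $E/k$ be a finite separable extension splitting $T$, and let $k'\supset E$. Then there is a homomorphism $\rho\colon G(k)\to GL_{2n+1}(k')$ whose restriction to $G^+$ has no standard description.
\end{prop}
\begin{proof}
Identify $G_E$ with the symplectic group of the polar form of $q(v)=\sum_{i=1}^nv_iv_{n+i}$. Since $U_E$ contains a long root group, we may assume that it contains the transvections $v\mapsto v+tv_{n+1}e_1$, where $e_1,\dots,e_{2n}$ is the standard basis. For $g\in G(E)$, the quadratic form $q(gv)-q(v)$ is additive. So it equals $\sum c_j(g)v_j^2$, where $c_j(g)=q(ge_j)$. Write $g^{(2)}$ for the matrix obtained by squaring the entries of $g$. The row vector $c(g)$ satisfies $c(gh)=c(g)h^{(2)}+c(h)$. Consequently, for any $E^2$-linear map $\ell\colon E\to E$, applied to each entry, the formula
$$
\rho(g)=\begin{pmatrix}1&\ell(c(g))\\0&g^{(2)}\end{pmatrix}
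$$
defines a representation of $G(E)$, and hence of $G(k)$.

We now choose $\ell$. The function $c_{n+1}$ takes the value $t$ on the transvection above, so its differential on $U_E$ at the identity is nonzero. As $U$ is an affine space over $k$, there is a $k$-morphism $\gamma\colon\A^1\to U$ such that the polynomial $P(t)=c_{n+1}(\gamma(t))\in E[t]$ has $P'(0)\neq0$. Write $P(t)=P_0(t^2)+tP_1(t^2)$, so that $P_1\neq0$. Let $E_0$ be the finite extension of $E^2$ generated by the coefficients of $P$.

Since $E/k$ is finite and separable, $E=E^2k$ has infinite degree over $E^2$, hence over $E_0$. Pick a sequence $s_1,t_1,s_2,t_2,\ldots$ in $k$ in which no term lies in the field generated over $E_0$ by the preceding ones. Then $1$ and the products $s_it_j$ are linearly independent over $E_0$. Take $\ell$ to be $E_0$-linear with $\ell(1)=0$ and $\ell(s_it_j)=\delta_{ij}$. Then
$$
\ell(P(s_it_j))=\delta_{ij}P_1(s_i^2t_j^2).
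$$
This is a diagonal matrix with infinitely many nonzero entries, so it has infinite rank.

On the other hand, $\ell(P(st))$ is an entry of $\rho(\gamma(st))$. If $\rho\vert_{G^+}$ had a standard description, this entry would be a polynomial function of $(f(s),f(t))\in C\times C$. It would then be a finite sum $\sum a_r(s)b_r(t)$, and the matrix above would have finite rank.
\end{proof}

The second construction is a Frobenius twist of the example of Borel and Tits (\cite{BT}, 8.18). It is related to the fact that algebraic rings in characteristic $p$ need not come from algebras (cf.\ \cite{IR}, \cite{BR}).

\begin{prop}\label{P:Ex2}
Suppose that $G$ is not of type $C$ if $p=2$, and let $k'\supset k$ satisfy $[k':k'^p]=\infty$. Then there exist an algebraic $k'$-group $G'$ and a homomorphism $\rho\colon G(k)\to G'(k')$ whose restriction to $G^+$ has no standard description.
\end{prop}
\begin{proof}
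Regard $k'$ as a $k$-module through $x\mapsto x^p$. A derivation with values in this module can be prescribed arbitrarily on a $p$-basis of $k$. So there is an additive map $\delta\colon k\to k'$ with
$$
\delta(xy)=x^p\delta(y)+y^p\delta(x)
$$
whose image spans an infinite-dimensional vector space over $k'^p$. Embed $G$ in $GL_r$ over $k$. Let $G'=M_r\rtimes GL_r$, where $g\in GL_r$ acts on the additive group $M_r$ by conjugation with $g^{(p)}$. Applying $\delta$ to matrix entries, we obtain a homomorphism
$$
\rho(g)=\big(\delta(g)(g^{(p)})^{-1},\,g\big).
$$

Suppose that $\rho=\sigma\circ F$ on $G^+$, and write $\sigma=(z,\sigma_1)$. The action of $GL_r$ on $M_r$ has zero differential. So $dz_1$ is a homomorphism from the Lie algebra $\g\otimes_kC$ to the abelian Lie algebra $M_r$. But $\g$ is perfect. Indeed, every root has nonzero differential (by (S4) if $p=2$, and because $\langle\alpha,\alpha^\vee\rangle=2$ otherwise), and the coroot vectors span $\Lie T$. Hence $dz_1=0$. The identity
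$$
z(gh)=z(g)+\sigma_1(g)^{(p)}\,z(h)\,(\sigma_1(g)^{(p)})^{-1}
$$
then shows that $dz$ vanishes everywhere.

On the smooth irreducible variety $(G^f)_K$, a regular function with zero differential is the $p$th power of a regular function. So each entry of $z$ is a $K$-linear, and hence a $k'$-linear, combination of $p$th powers of elements of $k'[G^f]$. It follows that the values of these entries on $G^f(k')$ lie in a finite-dimensional $k'^p$-subspace $\Lambda\subset k'$. Thus, for $g\in G^+$, all entries of $\delta(g)=z(F(g))g^{(p)}$ lie in $\Lambda$.

Take a line $\gamma\colon\A^1\to U$. Some entry $P(t)=\sum a_it^i$ of $\gamma(t)$ has $P'\neq0$. For $t\in k$, we have
$$
\sum\delta(a_i)t^{ip}+P'(t)^p\delta(t)=\delta(P(t))\in\Lambda .
$$
So $\delta(t)\in\Lambda+\sum k'^p\delta(a_i)$ for all but finitely many $t\in k$, contrary to the choice of $\delta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:2}.} Suppose first that $k$ embeds in a finite extension $l$ of $k'$. Enlarging $l$, we may assume that it contains a finite separable splitting field of $T$. Since (ii) fails, either $p=2$ and $G$ is of type $C$, or $[l:l^p]=[k':k'^p]=\infty$. One of the two propositions therefore gives an algebraic $l$-group $G''$ and a homomorphism $\rho\colon G(k)\to G''(l)$ such that $\rho\vert_{G^+}$ has no standard description over $l$.

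View $\rho$ as a homomorphism into $R_{l/k'}(G'')(k')$. A standard description over $k'$ would yield one over $l$, by extending scalars and composing with the canonical map $R_{l/k'}(G'')_l\to G''$. So there is none, and this remains true if the target is replaced by the closure $G'$ of $\rho(G^+)$.

To obtain a counterexample to (BT) as stated, it remains to check that $\rho(G(k))\subset G'(k')$. In type $C$, this holds because $G(k)=G^+$. In the situation of Proposition \ref{P:Ex2}, consider the ring homomorphism
$$
f\colon k\to C=l\times l[\varepsilon],\qquad x\mapsto(x,\,x^p+\delta(x)\varepsilon).
$$
The map $\rho$ is $f$-regular on $G(k)$, so it suffices to show that every regular function on $(G^f)_K$ vanishing on $F(G^+)$ vanishes on $F(G(k))$. Over the perfect field $K$, Lemma \ref{L:Dense} allows us to replace $f$ by a dense homomorphism, and then Lemma \ref{L:T}(b) gives what we need.

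Finally, suppose that $k$ embeds in no finite extension of $k'$, and let $\rho\colon G^+\to G'(k')$ be any homomorphism. Let $y_+\colon\Ga\to U_b$ come from (S3). Apply Lemma \ref{L:Add}(a) to $\nu=\rho\circ y_+$, with $L=k$ and $\Theta$ the set of nonzero squares. The field $L_0$ is $k$ or $k^2$, so it is isomorphic to $k$, and hence $\nu$ is trivial. Thus $\ker\rho$ is not central, and $\rho$ is trivial by (S1). \hfill$\Box$

\section{Applications to $G(k)$ and to more general groups}\label{S:A}

We first describe the homomorphisms that are defined on the whole group of rational points.

\begin{cor}\label{C:Full}
Under the hypotheses of Theorem \ref{T:1}, every homomorphism $\rho\colon G(k)\to G'(k')$ has the form
$$
\rho(g)=\sigma(F(g))\,\chi(g),
$$
where $\sigma\colon G^f\to G'$ is a $k'$-homomorphism and $\chi$ is a homomorphism from $G(k)/G^+$ to the centralizer of $\sigma(G^f)$ in $G'(k')$. If $\rho(G^+)$ is dense in $G'$, then $\chi$ has central image.
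\end{cor}
\begin{proof}
Take $f$ and $\sigma$ from Theorem \ref{T:1}, and define $\chi$ by the formula. For $h\in G^+$, both $\rho(g)$ and $\sigma(F(g))$ conjugate $\rho(h)$ to $\rho(ghg^{-1})$. So $\chi(g)$ centralizes $\rho(G^+)$, which is dense in $\sigma(G^f)$ by Lemma \ref{L:T}(b). It follows that $\chi$ is a homomorphism, and it is trivial on $G^+$.
\end{proof}

\begin{rem}
The factor $\chi$ cannot be omitted. Let $G=\mathbf{SL}_{n,D}$ in characteristic zero, where $n\geq2$ and $SK_1(D)\neq1$; such algebras were found by Platonov \cite{Pl}. The abelian group $G(k)/G^+\simeq SK_1(D)$ is killed by the index of $D$, so it has a nontrivial homomorphism $\chi$ into the center of $G(\bar k)$. If $g\mapsto g\chi(g)$ had the form $\sigma\circ F$ on all of $G(k)$, then $\chi$ would be $f$-regular for some dense $f$, and hence trivial by Lemma \ref{L:T}(b). This is why (BT) is stated for the restriction to $G^+$. Theorem 1 of \cite{IR1} should be read in the same way; its proof concerns $E_n(D)=G^+$.
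\end{rem}

\begin{cor}\label{C:SS}
Let $G=\prod R_{k_i/k}(G_i)$ be a simply connected semisimple $k$-group, where the $k_i/k$ are finite separable extensions and the $G_i$ are absolutely almost simple. Suppose that {\rm (i)} or {\rm (ii)} holds for each isotropic $G_i$. Then every homomorphism $\rho\colon G^+\to G'(k')$ has a standard description.
\end{cor}
\begin{proof}
We have $G^+=\prod G_i(k_i)^+$, and the anisotropic factors contribute nothing. For each isotropic factor, Theorem \ref{T:1} gives a dense $f_i\colon k_i\to C_i$ and a homomorphism $\sigma_i\colon G_i^{f_i}\to G'$. The image of $\sigma_i$ is the closure of $\rho(G_i(k_i)^+)$, so these images commute with each other. Let $C=\prod C_i$ and $f=(f_i\vert_k)$. The natural maps $k_i\otimes_kC\to C_i$ induce a homomorphism $G^f\to\prod G_i^{f_i}$. Its composition with $\prod\sigma_i$ is the required $\sigma$.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:3}.} Write $G=G_0\ltimes R$, where $R$ is the unipotent radical, and put $\fr=\Lie R$. Then $G^+=G_0^+\ltimes R(k)$, and $\rho\vert_{G_0^+}$ has a standard description by Corollary \ref{C:SS}. We will show that $\rho$ is quasi-regular on $R(k)$.

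Let $S$ be a maximal split torus of $G_0$. Lemma \ref{L:R}, applied to each factor, gives $S(k)\subset G_0^+$. Let $X\in\fr$ be a weight vector for $S$ of nonzero weight $a$. Then $a(S(k))$ contains all $n$th powers in $k^\times$ for some $n\geq1$. The ring generated by these powers contains $\Q$, and taking finite differences of $t^n$ shows that it is all of $k$. By Lemma \ref{L:Add}(b), the map $t\mapsto\rho(\exp tX)$ is quasi-regular. The same is then true for every $X$ in the set $\Xi$ of $G_0^+$-conjugates of such vectors.

The span $\fr_1$ of $\Xi$ is a $G_0$-submodule, since $G_0^+$ is dense in $G_0$. The torus $S$ acts trivially on $\fr/\fr_1$, and so does its normal closure, which is $G_0$. As $G$ is perfect,
$$
\fr=[\Lie G_0,\fr]+[\fr,\fr]=\fr_1+[\fr,\fr].
$$
Hence the $j$th lower central quotient of $\fr$ has a basis consisting of brackets $[X_1,[X_2,\dots,X_j]]$ with $X_i\in\Xi$. To each of these we attach the curve of iterated commutators
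$$
\gamma(t)=[\exp tX_1,[\exp X_2,\dots,\exp X_j]].
$$
It lies in the $j$th term of the lower central series of $R$, its image in the $j$th quotient is $t$ times the given bracket, and $\rho\circ\gamma$ is quasi-regular. The product of all these curves, ordered by $j$, is an isomorphism of $k$-varieties from an affine space onto $R$. So $\rho$ is quasi-regular on $R(k)$.

By Lemmas \ref{L:Dense} and \ref{L:Ext}, there are a dense $f$ and homomorphisms $\sigma_0\colon G_0^f\to G'$ and $\sigma_R\colon R^f\to G'$ describing $\rho$ on $G_0^+$ and on $R(k)$. The identity
$$
\sigma_0(g)\sigma_R(r)\sigma_0(g)^{-1}=\sigma_R(grg^{-1})
$$
holds on $F(G_0^+)\times F(R(k))$. This set is dense in $G_0^f\times R^f$ by Lemma \ref{L:Rat} and the proof of Lemma \ref{L:T}(b), which applies to $G_0$ because all of its factors are isotropic. Therefore $\sigma_0$ and $\sigma_R$ combine to a homomorphism $\sigma\colon G^f=G_0^f\ltimes R^f\to G'$ with $\sigma\circ F=\rho$ on $G^+$. \hfill$\Box$

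\end{document}
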